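\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\SLtR}{\mathrm{SL}_2(\R)}
\newcommand{\FVS}{\mathbf{V}(\Sigma)}
\newcommand{\cc}{\mathfrak{c}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{The Veech group of a strict dilation surface is never a lattice.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a discrete Veech group of a closed dilation surface is of convergence type, unless the surface is a translation surface. In particular it is not a lattice, as Duryev, Fougeron and Ghazouani expected. If moreover the genus is at most two, or if some singular point has non-trivial holonomy, we show that almost every directional foliation has a hyperbolic closed leaf. It follows that almost every translate of a piecewise affine circle homeomorphism, other than a rotation, is Morse--Smale.
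\end{abstract}

\maketitle

\section*{Notations}

\begin{itemize}
\item $\Sigma$ is a closed connected dilation surface, $S\neq\emptyset$ its singular set, and $\FVS\subset\SLtR$ its Veech group;
\item $\Hy$ is the upper half plane with curvature $-1$, and $\Delta$ its Laplacian;
\item $P_t=e^{t\Delta}$ is the heat semigroup of $\Hy$, and $P=P_1$;
\item $c$ and $C$ are positive constants which may change from line to line.
\end{itemize}

\section{Introduction.}

Take finitely many polygons in the plane and glue their sides in parallel pairs. When paired sides have equal lengths, the result is a translation surface. In general the gluing maps have the form $z\mapsto\lambda z+b$ with $\lambda>0$, and one gets a \textit{dilation surface} (an \textit{affine surface} in the preprint version of \cite{DFG}). We call it \textit{strict} if it is not a translation surface. It carries a foliation in each direction, and it can be deformed by $\SLtR$. Its stabiliser under this action is its \textit{Veech group}. A strict surface may have \textit{hyperbolic} closed leaves, which attract or repel their neighbours.

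Duryev, Fougeron and Ghazouani \cite{DFG} proved that, in genus at least $2$ and with Euclidean singular points, the Veech group is discrete except for an explicit family, the Hopf surfaces. They showed that a hyperbolic closed leaf prevents the group from being a lattice, and they expected that no strict surface has a lattice Veech group. The question is raised again in \cite[Question 7]{Gh2} and in \cite{Wang}, where Wang shows that the two multitwists given by a twisted Thurston construction do not generate a lattice. Tahar \cite{Ta1} described the Veech groups of surfaces with a horizon saddle connection.

Behind this lies the conjecture that every strict surface has a hyperbolic closed leaf, and even has one in almost every direction \cite{DFG,Ta2,BGT}. Boulanger, Ghazouani and Tahar \cite{BGT} proved that directions of closed leaves are dense, but the leaves they find may be flat. Tahar \cite{Ta2} proved that directions of hyperbolic leaves are dense when there is a horizon saddle connection. Statements of full measure were known for special families, notably for tori with two singular points \cite{Gh1}.

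\subsection*{Contents of the paper and results}

Our first result settles the lattice question in every genus.

\begin{theorem}\label{main}
Let $\Sigma$ be a strict dilation surface whose Veech group is discrete. Then $\FVS$ is of convergence type:
$$\sum_{g\in\FVS}\|g\|^{-2}<\infty .$$
In particular $\FVS$ is not a lattice.
\end{theorem}

For the strict surfaces of \cite{DFG}, the dichotomy `Hopf or discrete' thus becomes `Hopf or discrete of convergence type'. For a large class of surfaces we prove more.

\begin{theorem}\label{ae}
Let $\Sigma$ be a strict dilation surface which has genus at most $2$, or has a non-Euclidean singular point. Then the foliation in almost every direction has a hyperbolic closed leaf. If $\FVS$ is discrete, its limit set has measure zero.
\end{theorem}

By \cite[Theorem 1.4]{Ta2}, such a surface is therefore Morse--Smale in an open dense set of directions. The next statement was proved in \cite{Gh1} for almost every map with two break points.

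\begin{corollary}\label{circle}
Let $f$ be an orientation-preserving piecewise affine homeomorphism of $\R/\Z$ which is not a rotation. For almost every $t$, the map $f+t$ has rational rotation number and all its periodic orbits are hyperbolic.
\end{corollary}

We do not prove the conclusion of Theorem \ref{ae} in genus at least $3$ when all singular points are Euclidean. In that case Proposition \ref{reduction} reduces it to the non-existence of certain very rigid surfaces.

Section \ref{basics} gathers background. Section \ref{nondiv} shows that an $\SLtR$-orbit spends little time near infinity in moduli space, unless it sees cylinders of definite angle. Section \ref{residues} treats non-Euclidean singular points, Section \ref{veech} proves Theorem \ref{main}, and Section \ref{genus2} completes the proof of Theorem \ref{ae}.

\subsection*{About the methods.}

The non-divergence statement is modelled on those of \cite{KMS,EM} for translation surfaces. Their proofs use a global length and area, which we do not have, so we work with ratios of lengths. The use of subharmonicity and of the variation of Hodge norms comes from Kontsevich and Forni \cite{Forni}. Lemma \ref{energy} is a form of the theorem of the fixed part, and the proof of Theorem \ref{main} was suggested by the maximal Higgs property of Teichm\"uller curves \cite{Moller}. Section \ref{genus2} imitates the monotonicity of the rotation number.

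\section{Dilation surfaces.}\label{basics}

\subsection{Basics.}

\begin{definition}
A \textbf{dilation structure} is an atlas on $\Sigma\setminus S$ with transition maps $z\mapsto\lambda z+b$, $\lambda>0$, in which each $s\in S$ is the vertex of a cone. This means that there is a multivalued chart $z$ centred at $s$ such that $\log z$ increases by $\rho_s+2\pi i k_s$ after one turn, with $\rho_s\in\R$ and $k_s\geq1$ an integer. The point $s$ is \textbf{Euclidean} if $\rho_s=0$.
\end{definition}

The \textit{type} of $\Sigma$ is its genus together with the list of the $(k_s,\rho_s)$. Continuing a chart along a loop $\gamma$ multiplies it by a factor $e^{\rho(\gamma)}$, up to translation. This defines a class $\rho\in H^1(\Sigma\setminus S,\R)$, and $\Sigma$ is strict exactly when $\rho\neq0$.

An \textit{immersion} will always be a map from a plane domain (possibly many-sheeted) to $\Sigma\setminus S$ which is a dilation in charts. If an immersion $\varphi$ of a convex set satisfies $\varphi(z)=\varphi(z')$ with $z\neq z'$, then $[z,z']$ projects to a closed geodesic. If two immersions of convex sets agree near a point, they agree on the whole intersection.

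Every closed geodesic lies in a maximal \textit{cylinder}, each boundary of which contains a singular point \cite{DFG}. A cylinder is either flat, or a \textit{dilation cylinder}: the quotient of a sector of angle $a$ by $z\mapsto\lambda z$, with $\lambda>1$. The latter has modulus $a/\log\lambda$, and its closed leaves are hyperbolic. Only finitely many cylinders have angle larger than a given positive number \cite[Section 2]{Gh1}. We write $\Theta(\Sigma)$ for the largest angle, or $0$ if there is no dilation cylinder.

\subsection{Triangulations.}

We use the following theorem; see \cite{Veech}, the appendix of \cite{DFG}, and \cite[Sections 2 and 3]{BGT}.

\begin{theorem*}[Veech]
If $\Theta(\Sigma)<\pi$, every immersion of a disk extends continuously to the closed disk. The convex hulls of the singular boundary points of immersed disks form a decomposition of $\Sigma$ into polygons, the Delaunay decomposition.
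\end{theorem*}

We call such surfaces \textit{triangulable}, and we cut the Delaunay polygons into triangles. They have two further properties.

\begin{itemize}
\item[(E1)] Let a convex set be immersed, and let $p$ be a boundary point at which an inscribed disk is tangent. Then either $p$ is singular or the immersion extends near $p$.
\item[(E2)] An open sector of radius $R$ at a singular point is immersed as soon as no saddle connection shorter than $R$ starts in it.
\end{itemize}

The first is immediate. For the second, slide a small disk along a ray of the sector, and apply (E1) to the convex hull of this disk and the vertex.

For a regular point $x$, let $r(x)$ be the radius, in a chart, of the largest immersed disk $D_x$ centred at $x$. The singular points of $\partial D_x$, seen as points of the plane, are the \textit{nearest points} of $x$. They define the Voronoi decomposition, dual to the Delaunay one. The metric $|dz|/r$ does not depend on the chart; we call it the \textit{intrinsic metric}. The function $\log r$ is locally $1$-Lipschitz for it.

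A sequence of triangulated surfaces \textit{converges} if the gluing pattern is eventually constant and the triangles converge, up to dilation, to non-degenerate triangles. The holonomy, the complex structure and the harmonic forms then converge. Closed geodesics and dilation cylinders of the limit persist in nearby surfaces, with nearby directions.

\subsection{The disk of a surface.}

For $\tau\in\Hy$, let $\Sigma_\tau$ be the surface with charts $z_\tau=x+\tau y$. These are all the surfaces in the $\SLtR$-orbit of $\Sigma$, up to rotation. We measure vectors on $\Sigma_\tau$ with the unimodular norm
$$|v|_\tau=|v_1+\tau v_2|/\sqrt{\Im\tau}.$$
Then $\log|v|_\tau$ is half a Busemann function, centred at a point of $\partial\Hy$ which we identify with the direction of $v$. Hence $\log|v|_\tau-\log|v'|_\tau$ is harmonic and $1$-Lipschitz. The angle of an arc of directions, measured at $\tau$, is $\pi$ times its harmonic measure. Invariants of $\Sigma_\tau$ are viewed as functions of $\tau$; they are $\FVS$-invariant.

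The Beltrami coefficient of $\Sigma_\tau$ is holomorphic in $\tau$. So the normalised abelian differentials of the first and third kind have integrals, along fixed paths, which are holomorphic in $\tau$ \cite{Bers}.

The next lemma is a variant of an argument of \cite{DFG}.

\begin{lemma}\label{limitset}
If $\FVS$ is discrete and non-elementary, no direction in its limit set has a hyperbolic closed leaf.
\end{lemma}

\begin{proof}
There is no cylinder of angle at least $\pi$, since the boundary directions of such cylinders would form a finite invariant set. Suppose that the open arc $I$ of directions of a dilation cylinder meets the limit set. Then $I$ contains the repelling fixed point of a hyperbolic element $g$. The arcs $g^nI$ are distinct and their angles tend to $\pi$. This gives infinitely many cylinders of angle larger than $\pi/2$, which is impossible.
\end{proof}

Now let $\Sigma$ be triangulable. For each $s\in S$, fix a separatrix at $s$ and a chart centred at $s$ on a neighbourhood cut along it. In this chart, let $r_s(\tau)$ be the infimum of the lengths of the saddle connections starting at $s$. Let $R_s(\tau)$ be the supremum of the radii of the immersed disks with $s$ on their boundary. We put
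$$F(\tau)=\sum_{s\in S}\log^+\big(R_s(\tau)/r_s(\tau)\big).$$
Other choices change $F$ by a bounded amount, and not at all if the singular points are Euclidean.

\begin{lemma}\label{thick}
With constants depending only on the type:
\begin{enumerate}
\item $|F(\tau)-F(\tau')|\leq C(1+d(\tau,\tau'))$;
\item the surfaces of a given type with $F\leq M$ form a relatively compact family;
\item the complement of the cone neighbourhoods of radius $c\,r_s$ of the points $s$ has intrinsic area and diameter at most $C(1+F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $\SLtR$ of norm $K$ changes lengths by a factor at most $K$. It sends a disk of radius $R$ to an ellipse which contains a disk of radius $R/K^3$ tangent at any given boundary point. This gives (1). A Delaunay edge at $s$ has length at least $c\,r_s$, and the adjacent triangles have circumradius at most $CR_s$. So the sines of all Delaunay angles are at least $ce^{-F}$, which gives (2). The Voronoi cell of $s$ is star-shaped, lies between the radii $c\,r_s$ and $R_s$, and satisfies $r=|z|$. Integrating in polar coordinates gives (3).
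\end{proof}

\section{Non-divergence.}\label{nondiv}

In this section all surfaces are triangulable and of a fixed type.

\subsection{Corners.}

\begin{definition}
A \textbf{corner} $\cc$ is an open sector at a point $s\in S$, of angle between $\pi$ and $2\pi k_s$, bounded by two saddle connections $\sigma,\sigma'$. Develop the sector, and let $R_\cc$ be the infimum of the lengths of the saddle connections starting inside it. The \textbf{depth} of $\cc$ is
$$m_\cc=\log\frac{R_\cc}{\max(|\sigma|,|\sigma'|)}.$$
\end{definition}

The set of corners does not depend on $\tau$. Each $R_\cc$ is finite, since the corner contains an edge of any triangulation. The function $m_\cc$ is an infimum of $1$-Lipschitz harmonic functions, so it is $1$-Lipschitz and superharmonic. Let $\mu_\cc=-\Delta m_\cc\geq0$ be its Riesz measure.

\begin{lemma}\label{few}
At each $\tau$, at most $N$ corners have depth larger than $1$, where $N$ depends only on the type.
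\end{lemma}

\begin{proof}
Suppose that sides $\sigma$ and $\sigma_1$ of two such corners cross, with $|\sigma_1|\leq|\sigma|$ in a chart at the crossing. By (E2), a half-disk of radius $2|\sigma|$, centred at the vertex of the first corner, is immersed along $\sigma$. One endpoint of $\sigma_1$ lies in its interior, which is absurd. So the sides do not cross, and their number is bounded by the number of edges of a triangulation.
\end{proof}

\begin{lemma}\label{two}
Let $\mathcal V$ be a set of vectors with $R(\tau)=\inf_{v\in\mathcal V}|v|_\tau>0$. Let $\mu=-\Delta(\log R-\log|v_0|)$, which does not depend on $v_0\neq0$. Suppose that, at $\tau$, two vectors of $\mathcal V$ have length at most $KR(\tau)$ and span lines making an angle at least $1/K$. Then $\mu(B(\tau,K'))\geq1/K'$, where $K'$ depends only on $K$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of examples with $\tau=i$, $R(i)=1$ and $\mu\to0$ on compact sets. Choose $v_0\in\mathcal V$ with $|v_0|_i\to1$. Along a subsequence, $\log R-\log|v_0|$ converges to a harmonic function $u\leq0$ with $u(i)=0$, so $u=0$. One of the two given vectors has a limit $v'$ which is not parallel to the limit $v$ of $v_0$. Then $u\leq\log|v'|-\log|v|$, and the right side tends to $-\infty$ in the direction of $v'$. This is a contradiction.
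\end{proof}

When $\mathcal V$ is the set of saddle connections inside a corner $\cc$, we have $\mu_\cc\geq\mu$.

\subsection{Degenerating sequences.}

\begin{proposition}\label{degeneration}
Let $\Sigma_j$ be a sequence with $\Theta(\Sigma_j)\to0$ and $F(\Sigma_j)\to\infty$. Along a subsequence, there are corners $\cc_j$ with $m_{\cc_j}\to\infty$ whose saddle connections satisfy the hypothesis of Lemma \ref{two} with a fixed $K$.
\end{proposition}

\begin{proof}
We take all limits along a non-principal ultrafilter and drop the index $j$. We write $a\ll b$ if $a/b\to0$.

Suppose first that some cylinder has modulus tending to infinity. A singular point $s$ on its boundary is the vertex of a corner of angle $\pi$ facing the cylinder. Develop the cylinder so that the opposite boundary is at distance $1$ from $s$. Since $\Theta\to0$, the picture converges to a strip of height $1$, and the gaps between singular points on both boundary lines tend to $0$. All the singular points of the opposite line are visible from $s$, so this corner works. From now on the moduli of the cylinders are bounded.

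\smallskip
\noindent\textit{Step 1: there is $N_1$ such that, for every $x$, the points of $B(x,r(x)/10)$ have at most $N_1$ nearest points in total.}

Put $r=r(x)$. The disks $D_y$, for $y\in B(x,r/10)$, all contain $x$, so their immersions $\varphi_y$ are compatible. Fix a small $\delta$. If there are too many nearest points, the pigeonhole principle gives $y,y'$ with nearest points $p\neq p'$ such that:
\begin{itemize}
\item $|y-y'|\leq\delta r$ and $|p-p'|\leq\delta r$;
\item $p$ and $p'$ project to the same singular point, where the segments $[p,y]$ and $[p',y']$ make an angle at most $\delta$.
\end{itemize}
Hence $\varphi_{y'}\circ h=\varphi_y$ on $D_y\cap h^{-1}D_{y'}$, for some map $h(z)=p'+\lambda(z-p)$. By symmetry we may assume $\lambda\leq1$.

For $z\in B(y,r/2)$, both $z$ and $h(z)$ lie in $D_{y'}$ and have the same image. They are distinct, because an immersion is locally injective and $h\neq\mathrm{id}$. So the segments $[z,h(z)]$ are closed geodesics of one cylinder. If $\lambda=1$, its modulus is at least $1/\delta$. If $\lambda<1$, let $o$ be the fixed point of $h$. The angle of the cylinder is at least $cr/|y-o|$, so $|y-o|\gg r$. Then $1-\lambda=|p'-p|/|o-p|\leq C\delta r/|y-o|$, and the modulus is at least $c/\delta$. For small $\delta$ this contradicts the bound on the moduli.

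\smallskip
\noindent\textit{Step 2: a long wedge.}

By Lemma \ref{few}, there are at most $N$ sequences of corners with depth tending to infinity. In each of these corners $\cc$, choose a saddle connection of length at most $2R_\cc$, and call its limit direction \textit{forbidden}.

Since $F\to\infty$, there is $s\in S$ with $\ell:=r_s\ll R_s$. Take an immersed disk of radius comparable to $R_s$ with $s$ on its boundary. Choose a closed arc $J^+$ of directions pointing strictly into this disk in the limit, and containing no forbidden direction up to sign. Let $J$ be the open middle half of $J^+$. Let $L$ be the infimum of the lengths of the saddle connections leaving $s$ in $J$. Then $L\gg\ell$, and the sector $W$ of radius $L$ over $J$ is immersed by a map $\varphi$. We place its vertex at $0$, with its axis pointing upwards, and put $z_t=it$. For $t\leq L/2$ we have $ct\leq r(z_t)\leq t$.

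We claim that there is $\varepsilon>0$ such that, if $t\ll t'\ll L$, the points $\varphi(z_t)$ and $\varphi(z_{t'})$ never lie in the image of the same disk $B(x,\varepsilon r(x))$. Otherwise $\varphi(z)=\varphi(z_{t'})$ for some $z\in W$ with $|z-z_t|\leq3\varepsilon t$. Then $\varphi\circ h=\varphi$ on $W\cap h^{-1}W$, where $h$ is the dilation taking $z$ to $z_{t'}$ with ratio $\lambda=r(z_{t'})/r(z)$. This ratio is comparable to $t'/t$. Take $w$ with $t\ll|w|\ll L/\lambda$ and direction in the middle half of $J$. The segment $[w,h(w)]$ lies in $W$, and is a hyperbolic closed geodesic whose direction is asymptotic to that of $w$. This contradicts $\Theta\to0$.

The same argument, applied to a single surface, shows that $L$ is finite. Indeed an infinite ray returns to some compact subset of $\Sigma\setminus S$ at arbitrarily large times.

\smallskip
\noindent\textit{Step 3: most scales are surrounded by an annulus.}

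Let $Z$ consist of the Voronoi vertices and, on each Voronoi edge, the point where $r$ is smallest. Its cardinality is bounded. Along the edge dual to a Delaunay edge $e$, we have $r^2=|e|^2/4+u^2$, with $u$ a length parameter. So a point $y$ which has two nearest points at distance at least $\delta r(y)$ from each other lies within intrinsic distance $C(\delta)$ of $Z$.

Put $\Phi=10\pi\max k_s$. We claim that there is $K_0$ with the following property. If $t\leq L/2$ and $\varphi(z_t)$ is at intrinsic distance more than $K_0$ from $Z$, then $\varphi$ extends to
$$\{t/2\leq|z|\leq2t,\ |\arg z-\pi/2|\leq\Phi\}.$$

Fix a large $K_1$ and develop any path of intrinsic length at most $K_1$ starting at $z_t$. It is covered by a chain of at most $C(K_1)$ disks $B(x,r(x)/10)$ with $r(x)\leq e^{K_1}t$. If $K_0>K_1+1+C(\delta)$, two nearest points of the same point $y$ of such a disk are less than $\delta r(y)$ apart. By Step 1 and the connectedness of the disk, all its nearest points lie in a set of diameter at most $2N_1\delta r(x)$. So for small $\delta$, all nearest points along the path are within $t/100$ of each other.

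Apply this first to the segment $[z_t,z_{t/100}]$. The nearest points of its lower end are within $t/50$ of $0$. Hence, along every path as above, the nearest points are within $t/25$ of $0$. Now follow a radial segment and then a circular arc in the annular sector. As long as the intrinsic length is at most $K_1$, we have $r\geq t/3$. So this length stays below $3+6\Phi<K_1$, and $\varphi$ continues along the whole path. This proves the claim.

Call $t\in[\ell,L/2]$ \textit{active} if $\varphi(z_t)$ is within intrinsic distance $K_0$ of $Z$. The $K_0$-neighbourhood of $Z$ is covered by the images of boundedly many disks $B(x,\varepsilon r(x))$. By Step 2, chains $t_1\ll t_2\ll\dots\ll L$ of active scales have bounded length. Choose $d$ with $\ell\ll d\ll L$ and with $t\ll d$ for every active $t\ll L$. The first active scale after $d$, if any, is then comparable to $L$. So, for some fixed $\varepsilon_0\in(0,1/2)$, the map $\varphi$ extends to a neighbourhood of
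$$\mathcal A=\{d\leq|z|\leq\varepsilon_0L,\ |\arg z-\pi/2|\leq\Phi\}.$$

\smallskip
\noindent\textit{Step 4: the corner.}

The set $\{\Im z>y_0,\ |z|<\varepsilon_0L\}$ is immersed for $y_0=d$. Lower $y_0$ as far as possible; it stays non-negative because $0$ is singular. By (E1), the bottom side then contains a singular point $s'$, and $|s'|\leq d$ because $\mathcal A$ is immersed. The upper half-disk of radius $\varepsilon_0L/2$ centred at $s'$ is immersed.

There is a saddle connection of length $O(d)$ at $s'$. If $s'=0$, this holds because $\ell\ll d$. Otherwise consider a sector of radius $4d$ at $s'$, slightly wider than the triangle with vertices $s'$, $z_{2d}$ and $0$. It cannot be immersed, since $0$ is singular, so (E2) applies.

One turn around $s'$ multiplies lengths by a constant. So, for a suitable $C_0\geq10$, there are saddle connections of length at most $C_0d$ on both sides of the vertical, within an angle $4\pi k_{s'}$. Take the largest open sector around the vertical containing none of them. It is immersed up to radius $C_0d$, and its outer part lies in $\mathcal A$. By (E1), it is bounded by two saddle connections of length at most $C_0d$.

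Every ray of this sector continues through $\mathcal A$ up to length $\varepsilon_0L/2\gg d$. In particular the sector contains no other determination of its sides, so its angle is at most $2\pi k_{s'}$. It is therefore a corner $\cc$ containing the upper half-plane, with $R_\cc\geq\varepsilon_0L/2$ and $m_\cc\to\infty$.

Finally, some saddle connection leaves $s'$ in $J^+$ with length at most $3L$. If not, the sector of radius $3L$ over $J^+$ at $s'$ is immersed. As $|s'|\ll L$, this sector contains the far part of any saddle connection of length at most $2L$ leaving $s$ in $J$, including its endpoint. That is absurd. So $\cc$ contains a saddle connection of length $O(R_\cc)$ with direction in $J^+$, and another one whose limit direction is forbidden.
\end{proof}

\subsection{Tightness.}

Let $\chi$ be a convex, Lipschitz, $C^2$ function vanishing on $(-\infty,2]$. By Lemma \ref{few}, $h_\chi=\sum_\cc\chi(m_\cc)$ is a non-negative Lipschitz function on $\Hy$. We call a sequence of probability measures $\nu_n$ on $\Hy$ \textit{admissible} if, for all $\varepsilon>0$ and all such $\chi$,
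$$\nu_n(\Theta>\varepsilon)\to0\qquad\text{and}\qquad\liminf_n\int\Delta Ph_\chi\,d\nu_n\geq0 .$$

\begin{proposition}\label{tight}
If $(\nu_n)$ is admissible, then $\limsup_n\nu_n(F>M)\to0$ as $M\to\infty$.
\end{proposition}

\begin{proof}
Given $\eta>0$, choose $\chi$ with $\chi''\leq\eta$ and with $\chi'=1$ on some half-line $[M_\eta,\infty)$. Then $\Delta h_\chi\leq N\eta-\sum_\cc\chi'(m_\cc)\mu_\cc$. So the function
$$q_\eta=P\Big(\sum_\cc\mathbf 1_{\{m_\cc\geq M_\eta\}}\,\mu_\cc\Big)$$
satisfies $\limsup_n\int q_\eta\,d\nu_n\leq N\eta$.

Suppose that $\limsup_n\nu_n(F>M)>\delta>0$ for every $M$, and put $\eta_k=4^{-k}\delta/2N$. By Markov's inequality, $\limsup_n\nu_n(q_{\eta_k}>2^{-k})\leq2^{-k}\delta/2$. So for each $j$ there is a point $\tau_j$ with
$$F(\tau_j)>j,\qquad\Theta(\tau_j)\leq1/j,\qquad q_{\eta_k}(\tau_j)\leq2^{-k}\quad(1\leq k\leq j).$$
Along a subsequence, Proposition \ref{degeneration} and Lemma \ref{two} give corners with $m_{\cc_j}(\tau_j)\to\infty$ and $\mu_{\cc_j}(B(\tau_j,K'))\geq1/K'$. For each $k$ and all large $j$, we have $m_{\cc_j}\geq M_{\eta_k}$ on this ball. Hence $q_{\eta_k}(\tau_j)\geq c$, with $c$ independent of $k$. This is a contradiction.
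\end{proof}

Let $\mathcal B$ be the set of directions with no hyperbolic closed leaf, and let $b(\tau)$ be its harmonic measure. Suppose that $\mathcal B$ has positive measure. Then $\Sigma$ is automatically triangulable, and $b\to1$ along almost every ray ending in $\mathcal B$. Take any points $\tau_n$ with $b(\tau_n)\to1$, and define $\nu_n$ by
\begin{equation}\label{heat}
\int f\,d\nu_n=\frac1{T_n}\int_0^{T_n}P_tf(\tau_n)\,dt .
\end{equation}

\begin{lemma}\label{averages}
The sequence \eqref{heat} is admissible whenever $T_n$ grows fast enough.
\end{lemma}

\begin{proof}
We have $\Theta\leq\pi(1-b)$ and $\int(1-b)\,d\nu_n=1-b(\tau_n)\to0$. Moreover
$$\int\Delta Ph_\chi\,d\nu_n=\frac{P_{T_n+1}h_\chi(\tau_n)-Ph_\chi(\tau_n)}{T_n}\geq-\frac{h_\chi(\tau_n)+C}{T_n}.$$
It suffices to take $T_n\geq n\,(1+\max_\cc m_\cc^+(\tau_n))$.
\end{proof}

\section{Non-Euclidean singular points.}\label{residues}

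We compare the energy of the form $d\log r$, which represents $\rho$, with a harmonic function of $\tau$. Let $\ell_s=\log(r_s\sqrt{\Im\tau})$. It is the infimum of the harmonic functions $\log|v_1+\tau v_2|$ over the saddle connections $v$ at $s$. So it is superharmonic; we put $\mu_s=-\Delta\ell_s$.

\begin{lemma}\label{harmonic}
Let $\Sigma$ be triangulable. There are a harmonic function $H$ on $\Hy$ and constants $c_s\geq0$, positive when $\rho_s\neq0$, such that
$$H\leq C(1+F)+\sum_sc_s\ell_s .$$
\end{lemma}

\begin{proof}
Near $s$, put $\kappa_s=\rho_s/2\pi$ and $\zeta=(\log z_\tau)/(k_s-i\kappa_s)$. Then $w=e^\zeta$ is a holomorphic coordinate of $\Sigma_\tau$ at $s$, which depends holomorphically on $\tau$. On the cut neighbourhood, $\arg z_\tau$ is bounded uniformly in $\tau$. Hence
$$\Re\zeta=e_s\log|z_\tau|+O(1),\qquad e_s=k_s/(k_s^2+\kappa_s^2).$$
For a large constant $C_1$, the disk $N_s=\{\Re\zeta<e_s\ell_s-C_1\}$ lies in the Voronoi cell of $s$ and has radius comparable to $r_s$.

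Define $\xi=d\log r$ outside the disks $N_s$, and $\xi=\kappa_s\,d\Im\zeta$ inside. Near $\partial N_s$ we have $d\log r=k_s\,d\Re\zeta+\kappa_s\,d\Im\zeta$, and $\Re\zeta$ is constant on $\partial N_s$. So $\xi$ is closed and represents $\rho$. Let $\Sigma^\delta$ be the complement of the disks $\{|w|<\delta\}$. The energy of $d\log r$ is the intrinsic area, so Lemma \ref{thick} gives, for small $\delta$,
\begin{equation}\label{upper}
\int_{\Sigma^\delta}|\xi|^2+2\pi\sum_s\kappa_s^2\log\delta\ \leq\ C(1+F)+2\pi\sum_s\kappa_s^2e_s\ell_s .
\end{equation}

Fix a standard system of curves $a_i,b_i$ avoiding $S$. Let $\beta_\tau$ be the meromorphic differential with at most simple poles on $S$, with period $\rho_s$ around $s$ and period $\rho(a_i)$ along $a_i$. On the surface cut along these curves, let $g_s(\tau)$ be the limit as $x\to s$ of $\int_{x_0}^x\beta_\tau+i\kappa_s\zeta(x)$. It is holomorphic in $\tau$. The bilinear relations give
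$$\lim_{\delta\to0}\Big(\int_{\Sigma^\delta}|\Re\beta_\tau|^2+2\pi\sum_s\kappa_s^2\log\delta\Big)=\sum_i\rho(a_i)\Im\int_{b_i}\beta_\tau+\sum_s\rho_s\Im g_s(\tau).$$
Call the right side $H(\tau)$. It is harmonic.

The closed form $\xi-\Re\beta_\tau$ is smooth near $S$ and has zero periods along the $a_i$. The form $*\Re\beta_\tau=\Im\beta_\tau$ has zero periods along the $a_i$ and around $S$, and its primitive grows logarithmically. By the bilinear relations again, the integral over $\Sigma^\delta$ of their wedge product tends to $0$. Therefore
$$\int_{\Sigma^\delta}|\xi|^2\geq\int_{\Sigma^\delta}|\Re\beta_\tau|^2-o(1),$$
and \eqref{upper} concludes.
\end{proof}

\begin{proposition}\label{noneuclid}
If some singular point is not Euclidean, then $\mathcal B$ has measure zero.
\end{proposition}

\begin{proof}
Suppose not, and fix $s$ with $\rho_s\neq0$. Choose $\tau_n$ with $b(\tau_n)\to1$. Average Lemma \ref{harmonic} over circles centred at $\tau_n$, and then against the heat kernel, which is radial. Since $P_t\ell_s=\ell_s-\int_0^tP_u\mu_s\,du$, we get
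\begin{equation}\label{drift}
c_s\int_0^tP_u\mu_s(\tau_n)\,du\leq C\,P_tF(\tau_n)+K_n\qquad(t>0),
\end{equation}
where $K_n$ depends only on $\tau_n$. Take $T_n\geq n(1+|K_n|+F(\tau_n))$ large enough for Lemma \ref{averages}.

By Proposition \ref{tight}, there is $M_1$ with $\nu_n(F>M_1)\leq1/10$ for large $n$. Lemma \ref{two}, applied to two sides of a Delaunay triangle at $s$, gives $P\mu_s\geq c$ on $\{F\leq M_1\}$. So, for $t\geq T_n/2$ and $n$ large, the left side of \eqref{drift} is at least $c'T_n$, with $c'>0$ fixed.

Now fix $\delta>0$, and choose $M$ with $\nu_n(F>M)\leq\delta$ for large $n$. There is $t\in[T_n/2,T_n]$ with $P_t\mathbf 1_{\{F>M\}}(\tau_n)\leq3\delta$. By Lemma \ref{thick}(1), $P_t(F^2)(\tau_n)\leq CT_n^2$. By Cauchy--Schwarz, the right side of \eqref{drift} is at most $C(M+\sqrt\delta\,T_n)+T_n/n$. This is a contradiction for small $\delta$ and large $n$.
\end{proof}

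\begin{proof}[Proof of Corollary \ref{circle}]
Glue the top of $\R/\Z\times[0,1]$ to the bottom by $f$. The break points of $f$ become non-Euclidean singular points. The first return map in the direction $(t,1)$ is conjugate to $f+t$. For almost every $t$ it has a hyperbolic periodic orbit, by Proposition \ref{noneuclid}. For all but countably many $t$ there is no saddle connection. In that case no break point is periodic and there is no flat cylinder, so every periodic orbit is hyperbolic.
\end{proof}

\section{Veech groups.}\label{veech}

In this section $\Sigma$ is strict and its singular points are Euclidean. Thus $\rho$ is a non-zero class in $H^1(\Sigma,\R)$.

\subsection{The energy of the holonomy.}

Let $\alpha_\tau$ be the holomorphic $1$-form on $\Sigma_\tau$ whose real part represents $\rho$. Put $E(\tau)=\int_\Sigma|\Re\alpha_\tau|^2$.

\begin{lemma}\label{energy}
The function $1/E$ is superharmonic. If $E$ is constant, then the periods of $\alpha_\tau$ are constant, and its integrals along fixed paths are holomorphic in $\tau$.
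\end{lemma}

\begin{proof}
Choose a real symplectic basis of $H_1(\Sigma,\R)$ in which $\rho$ has zero $a$-periods and has $b$-periods $e_1=(1,0,\dots,0)$. Let $\omega_i$ be the normalised holomorphic forms, $\Pi(\tau)$ their period matrix, and $Y=\Im\Pi$. Then $E=(Y^{-1})_{11}$, that is,
$$1/E=\min\{v^TYv\ :\ v\in\R^g,\ v_1=1\}.$$
This is a minimum of harmonic functions.

Suppose that $E$ is constant, and let $v$ be the minimiser at some point. The harmonic function $v^TYv$ attains its minimum there, so it is constant. Thus $v$ is the minimiser everywhere, and $Yv=e_1/E$. The holomorphic function $\Pi v$ has constant imaginary part, so it is constant. Finally $\alpha_\tau=-iE\sum v_i\omega_i$.
\end{proof}

\begin{definition}
A strict surface with Euclidean singular points is \textbf{isoperiodic} if it has no dilation cylinder and $E$ is constant on $\Hy$.
\end{definition}

Let $\Sigma$ be isoperiodic. Every closed geodesic $\gamma$ satisfies
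\begin{equation}\label{vanish}
\int_\gamma\alpha_\tau=0 .
\end{equation}
Indeed $\gamma$ lies in a flat cylinder, whose modulus is unbounded as $\tau$ varies. This modulus times $|\int_\gamma\alpha_\tau|^2$ is at most $E$, and the period is constant.

\subsection{An area function.}

We keep $\Sigma$ isoperiodic, and allow constants to depend on $E$. Fix $s\in S$ and let $G_\tau(p)=\int_s^p\alpha_\tau$. Continue the chart at $s$ along the same path. Then $e^{-2\Re G_\tau}dx\,dy$ does not depend on the path, and we set
$$A_s(\tau)=\int_\Sigma e^{-2\Re G_\tau}\,dx\,dy .$$

\begin{lemma}\label{area}
We have $|\log(A_s/r_s^2)|\leq C(1+F)$. The function $\log A_s$ is subharmonic, and for every $M$ its Laplacian has a positive lower bound on $\{F\leq M\}$.
\end{lemma}

\begin{proof}
If two points of $D_x$ have the same image in $\Sigma$, they are joined by a closed geodesic. By \eqref{vanish}, $G_\tau$ takes the same value at both. So $G_\tau(D_x)$ has area at most $E$, and Bloch's theorem gives $|\alpha_\tau|\leq C|dz|/r$. The single-valued function $\Lambda=\log r-\Re G_\tau$ is therefore $C$-Lipschitz for the intrinsic metric.

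Let $B_{s'}$ be the cone neighbourhood of radius $r_{s'}/2$ of $s'\in S$. Its boundary has bounded intrinsic length, so $G_\tau$ has bounded oscillation on $B_{s'}$ by the maximum principle. The contribution of $B_{s'}$ to $A_s$ is thus comparable to the value of $e^{2\Lambda}$ on $\partial B_{s'}$. For $s'=s$, this value is comparable to $r_s^2$. The rest of $A_s$ is the integral of $e^{2\Lambda}$ against the intrinsic area. By Lemma \ref{thick}(3), $c\,r_s^2\leq A_s\leq e^{C(1+F)}r_s^2$.

By Lemma \ref{energy}, $G_\tau(p)$ is holomorphic in $\tau$, and $V=\partial_\tau G_\tau$ is a single-valued function on $\Sigma$. Differentiating under the integral gives
$$\Delta\log A_s=4(\Im\tau)^2\operatorname{Var}(V),$$
where the variance is taken for the probability measure $A_s^{-1}e^{-2\Re G_\tau}dx\,dy$. Locally $G_\tau=g(\tau,x+\tau y)$ with $g$ holomorphic, so $V=g_\tau+y\,g_z$. At $\tau=i$ this gives
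\begin{equation}\label{dbar}
\frac{\partial V}{\partial\bar z}=\frac i2\,\frac{\alpha_i}{dz}.
\end{equation}

Suppose that $F(\tau_n)\leq M$ and $\Delta\log A_s(\tau_n)\to0$. Move $\tau_n$ to $i$ by $\SLtR$, and pass to a limit surface. The forms $\alpha$ converge to a holomorphic form of energy $E>0$. On a fixed disk inside a triangle, the densities of the probability measures are bounded below. So $V$ minus a constant tends to $0$ in $L^2$ on this disk. By \eqref{dbar}, the limit form vanishes there, which is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

Suppose that $\Gamma=\FVS$ is of divergence type. We use the following classical facts \cite{Nicholls,Grig}. The limit set of $\Gamma$ is the whole circle. Positive superharmonic functions on $\Hy/\Gamma$ are constant. There are compactly supported smooth functions $\psi_n$ on $\Hy/\Gamma$, equal to $1$ on a fixed disk, with $\int|\nabla\psi_n|^2\to0$.

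By Lemma \ref{limitset}, $\Sigma$ has no dilation cylinder. By Proposition \ref{noneuclid}, its singular points are Euclidean. By Lemma \ref{energy}, $E$ is constant. So $\Sigma$ is isoperiodic.

Let $\nu_n$ be the probability measure with density proportional to $\psi_n^2$, lifted to a fundamental domain. For every bounded smooth $\Gamma$-invariant vector field $X$,
\begin{equation}\label{mean}
\Big|\int\operatorname{div}X\,d\nu_n\Big|\leq2\|X\|_\infty\frac{\|\nabla\psi_n\|_2}{\|\psi_n\|_2}\longrightarrow0 .
\end{equation}
Taking $X=\nabla Ph_\chi$ shows that $(\nu_n)$ is admissible. By Proposition \ref{tight}, there is $M_1$ with $\nu_n(F\leq M_1)\geq1/2$ for large $n$.

Put $u=P\big(\sum_s\log A_s\big)$. An element of $\Gamma$ permutes the functions $A_s$ up to constant factors, so $\nabla u$ is $\Gamma$-invariant. Each $\log r_s$ is Lipschitz. By Lemmas \ref{thick}(1) and \ref{area},
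$$|\nabla u|\leq C(1+F),\qquad\Delta u\geq0,\qquad\Delta u\geq c_1>0\ \text{ on }\{F\leq M_1\}.$$
We also have $|PF-F|\leq C$ and $|\nabla PF|\leq C$.

Let $\vartheta\geq0$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $M$, the vector field $X=\vartheta(PF/M)\nabla u$ is bounded and $\Gamma$-invariant. On the support of $\nabla\vartheta(PF/M)$, this gradient is $O(1/M)$ while $\nabla u$ is $O(M)$. Therefore
$$\operatorname{div}X\geq c_1\mathbf 1_{\{F\leq M_1\}}-C\,\mathbf 1_{\{F\geq M-C\}},$$
with $C$ independent of $M$. By \eqref{mean}, $c_1/2\leq C\limsup_n\nu_n(F\geq M-C)$. For large $M$ this contradicts Proposition \ref{tight}. \qed

\section{Cylinders on genus 2 surfaces.}\label{genus2}

We begin with a reduction which holds in every genus.

\begin{proposition}\label{reduction}
Let $\Sigma$ be strict, with Euclidean singular points. If $\mathcal B$ has positive measure, the closure of the $\SLtR$-orbit of $\Sigma$ contains an isoperiodic surface.
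\end{proposition}

\begin{proof}
The function $w=E^{-1/2}$ is positive and superharmonic, so its averages over circles centred at $i$ are bounded. On large circles, $b$ is close to $1$ on a definite proportion of the circle. Hence we can choose $\tau_n$ with $b(\tau_n)\to1$ and $w(\tau_n)\leq C$. The measures \eqref{heat} then satisfy
$$\int w\,d\nu_n\leq C,\qquad\int P(-\Delta w)\,d\nu_n\leq C/T_n\to0 .$$
By Lemma \ref{averages} and Proposition \ref{tight}, there are points $\tau'_n$ at which $F$ and $w$ are bounded, while $\Theta$ and $P(-\Delta w)$ tend to $0$.

Take a limit of the surfaces $\Sigma_{\tau'_n}$. It is strict because $w$ is bounded, and it has no dilation cylinder because $\Theta\to0$. On its disk, $w$ is harmonic and $w^2$ is superharmonic. So $2|\nabla w|^2=\Delta(w^2)\leq0$, and $E$ is constant.
\end{proof}

\begin{proposition}\label{lowgenus}
There is no isoperiodic surface of genus at most $2$.
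\end{proposition}

\begin{proof}
Suppose that $\Sigma$ is one. For each $M$, let $\mathcal K_M$ be the closure of the set of surfaces in its orbit with $F\leq M$. This set is compact, and its elements are strict and have no dilation cylinder. For a homology class $\gamma$, let $\|\gamma\|_\tau^2$ be the energy of the dual harmonic form on $\Sigma_\tau$.

\smallskip
\noindent\textit{Crossing geodesics.} By \cite[Theorem 1.1]{BGT}, the directions of closed geodesics are dense on every closed dilation surface. Flat closed geodesics in different directions are not homotopic in $\Sigma\setminus S$, since their holonomies are non-parallel translations. So only finitely many of them can be disjoint. Hence each surface of $\mathcal K_M$ has two crossing closed geodesics with directions within $\pi/4$ of any given one. By persistence and compactness, they can be chosen with norms at most $C(M)$.

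If closed geodesics $\gamma,\gamma'$ are oriented in directions $\theta\leq\theta'<\theta+\pi$, all their crossings are positive. So $\gamma\cdot\gamma'\geq0$, and $\gamma\cdot\gamma'\geq1$ if they cross. By \eqref{vanish}, all closed geodesics of $\Sigma$ lie in the kernel $Q\subset H_1(\Sigma,\R)$ of $\alpha_\tau$. This is a fixed symplectic subspace of codimension $2$. Thus the genus is $2$ and $Q$ is a plane.

\smallskip
\noindent\textit{Growth of norms.} Let $\kappa(\tau)=\max_{\gamma\neq0}|\nabla\log\|\gamma\|_\tau^2|$. The derivative of $\|\gamma\|_\tau^2$ is that of the energy of the harmonic form $\xi$, kept fixed. At each point of $\Sigma$ where $\xi\ne0$, the function $\log|\xi|_\tau^2$ is a Busemann function centred at the direction of $\ker\xi$. So $\kappa\leq1$, with equality only if this direction is constant for some $\xi$. In that case the holomorphic form $\xi+i{*\xi}$ is a constant multiple of $dz$ in each chart, and the surface is not strict. By compactness, $\kappa\leq1-c(M)$ on $\mathcal K_M$.

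\smallskip
\noindent\textit{Recurrent rays.} Let $\tau_\theta(t)$ be the unit speed ray from $i$ to $\theta$, and give the directions the harmonic measure at $i$. The measures \eqref{heat} with $\tau_n=i$ are admissible and radial, and they leave every compact set. By Proposition \ref{tight}, there are $M$ and an unbounded set of times $t$ at which $F(\tau_\theta(t))\leq M$ with probability at least $9/10$.

Choose $n$ such times, spaced more than $1$ apart, and a much later one $T$. With probability at least $7/10$, we have $F\leq M$ at time $T$ and at half or more of the $n$ earlier times. By Lemma \ref{thick}(1), these directions satisfy
\begin{equation}\label{good}
F(\tau_\theta(T))\leq M,\qquad\int_0^T\kappa(\tau_\theta(t))\,dt\leq T-cn .
\end{equation}

\smallskip
\noindent\textit{Counting.} Let $I_\theta$ be the arc of directions within $\pi/4$ of $\theta$, the angle being measured at $\tau_\theta(T)$. Seen from $i$, it has length at most $Ce^{-T}$. So we can find at least $ce^T$ directions $\theta_1<\theta_2<\cdots$ satisfying \eqref{good}, whose arcs are disjoint and lie in a common arc of length less than $\pi$.

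In $I_{\theta_k}$, choose crossing closed geodesics $\gamma_k,\gamma'_k$ with norms at most $C(M)$ at $\tau_{\theta_k}(T)$. By \eqref{good}, $\|\gamma_k\|_i\|\gamma'_k\|_i\leq Ce^{T-cn}$. Since $|\gamma_k\cdot\gamma'_k|\geq1$, the angle between them in the Euclidean plane $(Q,\|\cdot\|_i)$ is at least $ce^{cn-T}$.

Order and orient the list $\gamma_1,\gamma'_1,\gamma_2,\gamma'_2,\dots$ by increasing direction. Each term has non-negative intersection with every later one. So all terms lie in a closed half-plane of $Q$, and the sectors spanned by the pairs $(\gamma_k,\gamma'_k)$ have disjoint interiors. Adding their angles gives $ce^{cn}\leq\pi$, which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ae}]
The set $\mathcal B$ has measure zero by Proposition \ref{noneuclid} if some singular point is not Euclidean, and by Propositions \ref{reduction} and \ref{lowgenus} otherwise. By Lemma \ref{limitset}, the limit set of $\FVS$ is finite or contained in $\mathcal B$.
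\end{proof}

\section{Open problems.}

The main question left open is the following.

\begin{enumerate}
\item Is there an isoperiodic surface of genus at least $3$?
\end{enumerate}

Such a surface would be a counterexample to the conjecture that strict surfaces have a hyperbolic closed leaf. If there is none, Proposition \ref{reduction} extends Theorem \ref{ae} to all strict surfaces. Hence, within any given genus, the existence of one hyperbolic closed leaf on every strict surface is equivalent to its existence in almost every direction on every strict surface.

Two refinements of our theorems also remain open.

\begin{enumerate}
\setcounter{enumi}{1}
\item In genus at least $2$, is almost every direction which has a hyperbolic closed leaf Morse--Smale?
\item Does a discrete Veech group of a strict surface always have critical exponent less than $1$? For finitely generated groups this follows from Theorem \ref{main}.
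\end{enumerate}

\end{document}
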